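\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Approximating Capacitated Minimum Spanning Trees\\ with Unit and General Demands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Capacitated Minimum Spanning Tree problem asks for a cheapest spanning tree in which no subtree hanging from the root exceeds a given capacity. In general metrics, the best known approximation factors are $3$ for unit demands and $4$ for general demands, both due to Altinkemer and Gavish [Management Science, 1988]. We improve them to $2$ and $7/3$. The old factor of $3$ consists of $2$ for doubling a spanning tree and $1$ for connecting its pieces to the root. As in the algorithm of Alimi, Dahlmeier, M\"omke, Pabst and Vargas Koch for Graphic Multi-Path TSP, we sample paths from an LP solution and double only the edges that attach the remaining vertices. For unit demands, the amount saved on the sampled paths pays for all connections to the root. Together with a matching lower bound, this shows that the integrality gap of the standard LP for unit demands is exactly $2$.

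As a consequence, we also reduce the factor for the Capacitated Minimum Steiner Tree problem from $4.773$ to $3.443$. All our algorithms can be made deterministic.
\end{abstract}

\section{Introduction}

The Capacitated Minimum Spanning Tree problem (CMST) is a classical model for the design of access networks, studied since the 1960s~\cite{EW66}. An instance consists of a root $r$, a set $V$ of clients with demands $d_v\in[0,1]$, and a metric $c$ on $V\cup\{r\}$. We call the connected components obtained by deleting $r$ from a tree its \emph{branches}. The goal is to find a cheapest spanning tree in which each branch has total demand at most $1$. In Unit-Demand CMST, all demands equal $1/Q$ for an integer $Q$ that is part of the input, so a branch may contain at most $Q$ clients. This case is already NP-hard~\cite{Pap78}.

Altinkemer and Gavish~\cite{AG88} gave a $(3-2/Q)$-approximation algorithm for unit demands and a $4$-approximation algorithm for general demands. To our knowledge, the constants $3$ and $4$ have not been improved for general metrics since then. We first improve the unit-demand bound.

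\begin{theorem}\label{thm:main}
There is a deterministic $(2-1/Q)$-approximation algorithm for Unit-Demand CMST.
\end{theorem}

The algorithm starts from an optimal solution to the standard LP relaxation. From this solution it samples paths from the root, where a path ending in client $v$ is present with probability $d_v$. All other vertices are attached by doubled edges. After shortcutting, we have a collection of paths that start at the root and cover all clients. We split them into pieces that respect the capacity and join each piece to the root by a direct edge, called a \emph{spoke}. The guarantee holds relative to the LP value, and we show that the constant $2$ is optimal for this LP.

The outline resembles that of the $2$-approximation algorithm for Graphic Multi-Path TSP by Alimi, Dahlmeier, M\"omke, Pabst and Vargas Koch~\cite{ADMPV}. In their problem, connecting the terminal pairs and covering the vertices by doubled edges would cost $1+2$ times the optimum if done separately. They sample the paths from an LP solution and show that the cost of doubling absorbs the cost of the paths. The factor $3$ for CMST has the same form. Altinkemer and Gavish pay $2$ for doubling a minimum spanning tree, and they pay the \emph{radial bound}
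\[
R\coloneqq\sum_{v\in V}d_v\,c(r,v),
\]
which is at most the optimum, for the spokes. In our algorithm the edges of the sampled paths are not doubled. This saves at least $R$ in expectation, which is what the spokes cost.

There is one obstacle. If paths are sampled independently, as in~\cite{ADMPV}, they can overlap, and the second copy of a shared edge is saved only once. We cannot afford this loss, because the spokes need the entire saving. We show that the paths and the connecting edges can be sampled jointly, such that the paths meet only in the root and every edge appears with probability equal to its LP value.

With general demands, a large client that does not fit into the current piece can force two spokes, one before it and one after it. The sampling helps here as well. A large client is likely to be the endpoint of a path, and then no spoke is needed after it.

\begin{theorem}\label{thm:general}
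There is a deterministic $7/3$-approximation algorithm for CMST.
\end{theorem}

Finally, Section~\ref{sec:steiner} treats the Capacitated Minimum Steiner Tree problem, in which the tree may use additional vertices without demand. Let $\rho$ be an approximation factor for the ordinary Steiner tree problem. The known factors in general metrics are $2\rho+2$ for general demands and $2\rho+1$ for unit demands~\cite{AG88,JR05}. The underlying algorithm is at its worst when $R$ is large, and in that case little is lost by ignoring the Steiner vertices.

\begin{theorem}\label{thm:steiner}
A $\rho$-approximation algorithm for Steiner Tree yields an approximation algorithm for Capacitated Minimum Steiner Tree with factor $(24+10\rho)/11$. For unit demands, the factor is $(4+4\rho)/3$.
\end{theorem}

With $\rho=\ln 4+\varepsilon$~\cite{BGRS}, these factors are below $3.443$ and $3.182$, compared with the previous $4.773$ and $3.773$.

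\subsection{Further Related Work}

Jothi and Raghavachari~\cite{JR05} obtained a factor of $\gamma+2$ for CMST, where $\gamma$ is the inverse Steiner ratio of the metric. This improves on $4$ in the Euclidean and rectilinear planes, but $\gamma=2$ in general. They also gave a $2.9$-approximation algorithm for unit demands in the plane. Hassin, Ravi and Salman~\cite{HRS04} studied a related cable installation problem in which, unlike in CMST, different subtrees may share vertices.

Splitting a tour at a random offset goes back to the work of Haimovich and Rinnooy Kan~\cite{HR85} on capacitated vehicle routing. Blauth, Traub and Vygen~\cite{BTV} improved on that method by exploiting the structure of instances with a large radial bound. The closest precedent for our accounting is the $3.9365$-approximation algorithm of Friggstad and M\"omke~\cite{FM25} for vehicle routing with several depots. They sample trees independently from an LP, leave one path in each tree undoubled, and compare the saving with the radial bound. Guarantees for vehicle routing transfer directly to CMST only with the loss of a factor $2$, which comes from turning an optimal tree into tours. The splitting rule in Section~\ref{sec:general} is the reserve-tank rule of Friggstad, Mousavi, Rahgoshay and Salavatipour~\cite{FMRS}.

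Our sampling step rests on matroid intersection. Using it to find a constrained forest that is then doubled is an established technique in routing; see Chalasani and Motwani~\cite{CM99}, and Bae and Rathinam~\cite{BR12} for forests that pair depots with terminals. For Multi-Path TSP itself, the sampling approach of~\cite{ADMPV} builds on that of B\"ohm, Friggstad, M\"omke and Spoerhase~\cite{BFMS}. Alimi and Ruderer~\cite{AR26} recently extended it to general metrics and reached a factor below $1.8833$.

\section{An LP-Formulation}

We use the following formal definition.\\[1em]
\textsc{Capacitated Minimum Spanning Tree}\vspace*{-0.2cm}
\begin{description}
\item[Input:] A complete graph $G=(V\cup\{r\},E)$ with $r\notin V$, costs $c\colon E\to\mathbb{Q}_{\ge0}$ that satisfy the triangle inequality, and rational demands $d_v\in[0,1]$ for $v\in V$.\vspace*{-0.2cm}
\item[Question:] Find a cheapest spanning tree of $G$ in which every branch has total demand at most $1$.
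\end{description}

We abbreviate $\ell_v\coloneqq c(r,v)$, so that $R=\sum_{v\in V}d_v\ell_v$. For a vertex set $U$, let $E[U]$ be the set of edges with both ends in $U$, and let $\delta(v)$ be the set of edges incident to $v$. We write $x(F)\coloneqq\sum_{e\in F}x_e$, $d(U)\coloneqq\sum_{v\in U}d_v$, and $a^+\coloneqq\max\{a,0\}$.

The relaxation (LP) adds the fractional capacity inequalities to the spanning tree polytope.
\begin{alignat}{3}
&\text{minimize}\quad & \sum_{e\in E}c(e)&\,x_e && \notag\\
&\text{s.\,t.} & x(E)&=|V|, && \label{lp:total}\\
&& x(E[U])&\le |U|-1, &\qquad&\forall\,\emptyset\ne U\subseteq V\cup\{r\}, \label{lp:forest}\\
&& x(E[U])&\le |U|-d(U), &&\forall\,U\subseteq V, \label{lp:cap}\\
&& x_e&\ge0, &&\forall\,e\in E. \label{lp:nonneg}
\end{alignat}
We write $\LP$ for its optimal value.

The incidence vector of a feasible tree $T$ clearly satisfies \eqref{lp:total}, \eqref{lp:forest} and \eqref{lp:nonneg}. For \eqref{lp:cap}, note that the forest induced by $T$ on $U\subseteq V$ has $|U|-|T\cap E[U]|$ components. Each component lies within one branch and so has demand at most $1$. Hence there are at least $d(U)$ components, and $\LP$ is a lower bound on the optimum. The same argument allows $d(U)$ to be replaced by $\lceil d(U)\rceil$. This gives the \emph{rounded capacity inequalities} used in exact algorithms~\cite{Hal96}, which our algorithms do not need.

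For $x\ge0$, the functions $U\mapsto|U|-x(E[U])$ and $U\mapsto|U|-d(U)-x(E[U])$ are submodular. The constraints can therefore be separated in polynomial time, and the ellipsoid method solves (LP)~\cite{GLS}.

As an example, take three clients of demand $1/2$ at a common location at distance $1$ from the root. Every feasible tree has at least two branches and costs at least $2$. The vector with $x_e=1/2$ on all six edges is feasible for (LP) and costs $3/2$.

\section{Unit-Demand CMST}\label{sec:unit}

This section contains the proof of Theorem~\ref{thm:main}. The algorithm has three phases, summarized in Algorithm~\ref{alg:unit}. The first two work for arbitrary demands and will be reused later.

Call a pair $(T,Z)$ \emph{admissible} if $T$ is a spanning tree of $G$, $Z\subseteq V$, and each branch of $T$ contains at most one client from $Z$. Equivalently, the $r$-$z$ paths in $T$ for $z\in Z$ pairwise share no vertex other than $r$. The tree $T$ is allowed to violate the capacity. Given an optimal solution $x$ to (LP), the first phase samples an admissible pair such that
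\begin{equation}\label{eq:marginals}
\Prob[e\in T]=x_e\quad\text{for all }e\in E,\qquad
\Prob[v\in Z]=d_v\quad\text{for all }v\in V.
\end{equation}
The $r$-$z$ paths in $T$ for $z\in Z$ are the \emph{sampled paths}. On average they form a flow that sends $d_v$ units from the root to each client $v$ and uses each edge $e$ to an extent of at most $x_e$.

A \emph{route} is a simple path $(v_0,v_1,\dots,v_m)$ with $v_0=r$ and $m\ge 1$. The second phase doubles the edges of $T$ outside the sampled paths and shortcuts each branch to a route. If the branch contains a client from $Z$, its route ends in that client.

The third phase restores the capacity constraint. To \emph{cut} the edge $\{v_{i-1},v_i\}$ of a route means to replace it by the spoke $\{r,v_i\}$; for $i=1$ this changes nothing. We cut every $Q$-th edge, starting from a random offset.

\begin{algorithm}[t]
\caption{Algorithm for Unit-Demand CMST}\label{alg:unit}
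\begin{algorithmic}[0]
\State \textbf{Input:} A CMST instance with $d_v=1/Q$ for all $v\in V$.
\State \textbf{Output:} A spanning tree $F$ with at most $Q$ clients per branch.
\State Solve (LP) and let $x$ be an optimal solution.
\State \textbf{Sampling Phase:}
\State Sample an admissible pair $(T,Z)$ satisfying \eqref{eq:marginals}, using Lemma~\ref{lem:sample}.
\State \textbf{Reconnection Phase:}
\For{each branch $B$ of $T$}
  \State Let $T_B$ consist of $B$ and the edge of $T$ that joins $B$ to $r$.
  \State Let $z_B$ be the client from $Z$ in $B$ if there is one, and any client of $B$ otherwise.
  \State Turn $T_B$ into a route $W_B$ through the clients of $B$ that ends in $z_B$, using Lemma~\ref{lem:double}.
\EndFor
\State \textbf{Splitting Phase:}
\State Choose $j\in\{1,\dots,Q\}$ uniformly at random.
\For{each route $W_B=(v_0,\dots,v_m)$}
  \State Cut $\{v_{i-1},v_i\}$ for all $i\in\{1,\dots,m\}$ with $i\equiv j\pmod Q$.
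\EndFor
\State \Return the resulting edge set $F$.
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

We first show that the sampling phase can be carried out. We rely on three standard facts.
\begin{enumerate}
\item[(F1)] The convex hull of the forests of a graph consists of the vectors $y\ge0$ with $y(E[U])\le|U|-1$ for every nonempty vertex set $U$ \cite[Chapter~50]{Sch03}.
\item[(F2)] For two matroids on the same ground set, the convex hull of the common independent sets is the intersection of the two independent set polytopes. A common independent set of maximum weight can be found in polynomial time (Edmonds~\cite{Edm70}; see \cite[Chapter~41]{Sch03}).
\item[(F3)] If linear functions can be optimized over a $0/1$-polytope in $\mathbb{R}^N$ in polynomial time, then any rational point of the polytope can be written in polynomial time as a convex combination of at most $|N|+1$ vertices \cite[Chapter~6]{GLS}.
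\end{enumerate}

\begin{lemma}\label{lem:sample}
Let $x$ be a rational feasible solution to (LP), for arbitrary demands. In polynomial time, we can compute a distribution on at most $|E|+|V|+1$ admissible pairs that satisfies \eqref{eq:marginals}.
\end{lemma}

\begin{proof}
Introduce a new vertex $r'$ and a new edge $a_v=\{r',v\}$ for each $v\in V$. Let $A\coloneqq\{a_v: v\in V\}$ and $N\coloneqq E\cup A$, and let $G'$ be the graph $(V\cup\{r'\},E[V]\cup A)$. We define two matroids on $N$. A set $I\subseteq N$ is independent
\begin{itemize}
\item in $M_1$ if $I\setminus A$ is a forest in $G$, and
\item in $M_2$ if $I\setminus\delta(r)$ is a forest in $G'$.
\end{itemize}
Each of them is the direct sum of a graphic matroid and a free matroid, so its independent set polytope is the product of a forest polytope and a unit cube.

Define $y\in\mathbb{R}^N$ by $y_e\coloneqq x_e$ for $e\in E$ and $y_{a_v}\coloneqq d_v$ for $v\in V$. All entries of $y$ lie in $[0,1]$; for $e\in E$ this follows from \eqref{lp:nonneg} and from \eqref{lp:forest} with $|U|=2$. By \eqref{lp:forest} and (F1), $y$ lies in the polytope of $M_1$. For $M_2$ we check the forest inequalities of $G'$. For a nonempty set $U\subseteq V$, the inequality is \eqref{lp:forest}. For a set $U\cup\{r'\}$ with $U\subseteq V$, it reads
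\[
x(E[U])+d(U)\le|U|,
\]
which is \eqref{lp:cap}. Thus $y$ lies in both polytopes.

By (F2) and (F3), we can write $y$ as a convex combination of at most $|N|+1$ common independent sets. Draw $I$ from this combination and set $T\coloneqq I\cap E$ and $Z\coloneqq\{v: a_v\in I\}$. Then \eqref{eq:marginals} holds.

It remains to check admissibility. The set $T$ is a forest on $|V|+1$ vertices, so $|T|\le|V|$. Since $\E[|T|]=x(E)=|V|$, it is a spanning tree with probability $1$. Suppose that two distinct clients $u,v\in Z$ lie in the same branch. The $u$-$v$ path in that branch uses only edges of $E[V]$, and together with $a_u$ and $a_v$ it forms a cycle in $G'$. This contradicts the independence of $I$ in $M_2$.
\end{proof}

The reconnection phase uses the usual doubling argument for paths.

\begin{lemma}\label{lem:double}
Let $H$ be a tree containing $r$, let $U$ be a set of clients in $H$, and let $z\in U$. In polynomial time, we can find a route that visits exactly the clients in $U$, ends in $z$, and costs at most $2c(H)-\ell_z$.
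\end{lemma}

\begin{proof}
Let $P$ be the $r$-$z$ path in $H$, and double every edge of $H$ outside $P$. The resulting multigraph is connected, and only $r$ and $z$ have odd degree. It therefore has an Euler walk from $r$ to $z$, of cost $2c(H)-c(P)\le2c(H)-\ell_z$. Keep the initial occurrence of $r$, the final occurrence of $z$, and one occurrence of each client in $U\setminus\{z\}$. By the triangle inequality, skipping all other occurrences does not increase the cost.
\end{proof}

\begin{lemma}\label{lem:correct}
Algorithm~\ref{alg:unit} returns a feasible solution in polynomial time.
\end{lemma}

\begin{proof}
The running time follows from Lemmas~\ref{lem:sample} and~\ref{lem:double}. Each client lies on exactly one route, so the routes together form a spanning tree. Cutting an edge detaches the part of the route behind it and attaches that part to $r$, which again gives a spanning tree. Among any $Q$ consecutive edges of a route, one is cut. Hence no branch of $F$ contains more than $Q$ clients.
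\end{proof}

\subsection{Approximation Guarantee}

Let $c(W)\coloneqq\sum_B c(W_B)$ be the total cost of the routes before splitting. The next lemma measures what the sampled paths save.

\begin{lemma}\label{lem:routes}
For arbitrary demands, the first two phases of Algorithm~\ref{alg:unit} have the following properties.
\begin{enumerate}
\item[(a)] $\E[c(W)]\le2\cdot\LP-R$.
\item[(b)] Each client $v$ is the last vertex of its route with probability at least $d_v$.
\end{enumerate}
Moreover, $R\le\LP$.
\end{lemma}

\begin{proof}
The trees $T_B$ partition the edges of $T$. By admissibility, every $z\in Z$ equals $z_B$ for its own branch $B$. Together with \eqref{eq:marginals}, this proves (b). Summing the bound of Lemma~\ref{lem:double} over all branches gives
\begin{equation}\label{eq:routes}
c(W)\le2c(T)-\sum_{z\in Z}\ell_z .
\end{equation}
By \eqref{eq:marginals}, we have $\E[c(T)]=\LP$ and $\E[\sum_{z\in Z}\ell_z]=R$, which proves (a). Finally, the sampled paths are edge-disjoint, so $\sum_{z\in Z}\ell_z\le c(T)$. Taking expectations yields $R\le\LP$.
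\end{proof}

\begin{lemma}\label{lem:unit}
The tree returned by Algorithm~\ref{alg:unit} has expected cost at most $(2-1/Q)\cdot\LP$.
\end{lemma}

\begin{proof}
Fix the routes, and charge each client for the edge that joins it to its parent in $F$. For a client $v_i$, this is the spoke with probability $1/Q$ and the route edge $\{v_{i-1},v_i\}$ otherwise. Summing over all clients, we obtain
\begin{equation}\label{eq:unitsplit}
\E[c(F)\mid\text{routes}]=\Bigl(1-\frac1Q\Bigr)c(W)+\frac1Q\sum_{v\in V}\ell_v=\Bigl(1-\frac1Q\Bigr)c(W)+R .
\end{equation}
Lemma~\ref{lem:routes} now gives
\[
\E[c(F)]\le\Bigl(1-\frac1Q\Bigr)(2\cdot\LP-R)+R=\Bigl(2-\frac2Q\Bigr)\LP+\frac RQ\le\Bigl(2-\frac1Q\Bigr)\LP.\qedhere
\]
\end{proof}

As $Q$ grows, no rounding of (LP) can do better.

\begin{corollary}\label{cor:gap}
For Unit-Demand CMST with capacity $Q$, the integrality gap of (LP) lies between $2-\frac{2}{Q+1}$ and $2-\frac1Q$. Its supremum over all $Q$ is exactly $2$. Both statements remain true if the rounded capacity inequalities are added.
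\end{corollary}

\begin{proof}
The upper bound follows from Lemma~\ref{lem:unit}. For the lower bound, take $n$ clients, one of which is a hub $h$. The edges in $\delta(h)$ cost $1$ and all other edges cost $2$, which is a metric. In a feasible tree, $h$ is adjacent to at most $Q-1$ clients and possibly to $r$. So at most $Q$ of the $n$ edges cost $1$, and the optimum is at least $2n-Q$.

Both $\delta(h)$ and $\delta(r)$ are spanning trees. Let $x$ be the convex combination of their incidence vectors with coefficients $1-1/Q$ and $1/Q$, respectively. It satisfies \eqref{lp:total}, \eqref{lp:forest} and \eqref{lp:nonneg}. Let $U\subseteq V$. If $h\notin U$, then $x(E[U])=0$. If $h\in U$, then
\[
x(E[U])=\Bigl(1-\frac1Q\Bigr)(|U|-1)=|U|-\frac{|U|+Q-1}{Q}\le|U|-\Bigl\lceil\frac{|U|}{Q}\Bigr\rceil .
\]
Thus $x$ satisfies the rounded capacity inequalities. Its cost is at most $(1-1/Q)n+2n/Q=(1+1/Q)n$. Letting $n\to\infty$ shows that the gap is at least $2Q/(Q+1)$.
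\end{proof}

\subsection{Derandomization}

The following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:derand}
For unit demands, a feasible tree of cost at most $(2-1/Q)\cdot\LP$ can be computed deterministically in polynomial time.
\end{lemma}

\begin{proof}
If $Q\ge|V|$, a minimum spanning tree is feasible and costs at most $\E[c(T)]=\LP$. Otherwise, try all pairs $(T,Z)$ from Lemma~\ref{lem:sample} and all $Q$ offsets. There are polynomially many outcomes, and the cheapest costs no more than the expectation in Lemma~\ref{lem:unit}.
\end{proof}

In fact, (LP) is needed only for the analysis. By \eqref{eq:routes} and \eqref{eq:unitsplit}, it suffices to find an admissible pair that minimizes $2c(T)-\sum_{z\in Z}\ell_z$. Give each $e\in E$ the weight $K-2c(e)$ and each $a_v$ the weight $\ell_v$, where $K>2c(E)+\sum_v\ell_v$. A maximum-weight common independent set of $M_1$ and $M_2$ then contains a spanning tree of $G$ and yields such a pair.

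\section{CMST with General Demands}\label{sec:general}

For general demands we change only the splitting phase. We place cut points at distance $1-\sigma$ along the cumulative demand of each route, where $\sigma\in[0,1)$ is a parameter. As in~\cite{FMRS}, the remaining capacity $\sigma$ is a reserve for a client that reaches slightly beyond a cut point.

Formally, let $L\coloneqq1-\sigma$, choose $\theta\in[0,L)$ uniformly at random, and let $\Gamma\coloneqq\theta+L\mathbb{Z}$. For a route $(v_0,\dots,v_m)$, let $s_i\coloneqq d_{v_1}+\dots+d_{v_i}$, with $s_0=0$. We say that
\begin{itemize}
\item $v_i$ is \emph{hit} if the interval $(s_{i-1},s_i]$ contains a point of $\Gamma$, and
\item $v_i$ \emph{overflows} if the interval $(s_{i-1},s_i-\sigma]$ contains a point of $\Gamma$.
\end{itemize}
The second interval is empty if $d_{v_i}\le\sigma$. We cut the edge after each client that is hit and the edge before each client that overflows; see Algorithm~\ref{alg:general}.

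\begin{algorithm}[h]
\caption{Algorithm for CMST with general demands}\label{alg:general}
\begin{algorithmic}[0]
\State \textbf{Input:} A CMST instance.
\State \textbf{Output:} A spanning tree $F$ with demand at most $1$ per branch.
\State Compute routes by the sampling and reconnection phases of Algorithm~\ref{alg:unit}.
\State Set $\sigma\coloneqq1/4$.
\State \textbf{Splitting Phase:}
\State Choose $\theta\in[0,1-\sigma)$ uniformly at random, independently of the routes.
\For{each route $(v_0,\dots,v_m)$ and each $i\in\{2,\dots,m\}$}
  \If{$v_{i-1}$ is hit or $v_i$ overflows}
    \State Cut $\{v_{i-1},v_i\}$.
  \EndIf
\EndFor
\State \Return the resulting edge set $F$.
\end{algorithmic}
\end{algorithm}

Our bound on the splitting cost treats the last client of each route separately.

\begin{lemma}\label{lem:split}
Consider routes of total cost $c(W)$ that visit each client exactly once, and let $Y$ be the set of their last vertices. For every $\sigma\in[0,1)$, the splitting phase returns a feasible tree $F$ with
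\[
\E[c(F)]\le c(W)+\frac1{1-\sigma}\Bigl(\sum_{v\in V\setminus Y}d_v\ell_v+\sum_{v\in V}(d_v-\sigma)^+\ell_v\Bigr).
\]
A feasible tree of at most this cost can be found deterministically in polynomial time.
\end{lemma}

\begin{proof}
As in Lemma~\ref{lem:correct}, $F$ is a spanning tree. Each branch consists of consecutive clients $v_p,\dots,v_q$ of one route. If $p=q$, its demand is at most $1$. If $p<q$, then none of $v_p,\dots,v_{q-1}$ is hit and $v_q$ does not overflow. Hence the interval $(s_{p-1},\max\{s_{q-1},s_q-\sigma\}]$ contains no point of $\Gamma$, so its length is less than $L$. The demand of the branch is therefore $s_q-s_{p-1}<L+\sigma=1$.

By the triangle inequality, cutting $\{v_{i-1},v_i\}$ increases the cost by
\[
\ell_{v_i}-c(v_{i-1},v_i)\le\min\{\ell_{v_{i-1}},\ell_{v_i}\}.
\]
We charge this increase to $v_{i-1}$ if that client is hit, and to the overflowing client $v_i$ otherwise. A client $v$ thus pays at most $\ell_v$ for being hit and at most $\ell_v$ for overflowing. It never pays for being hit if $v\in Y$, since no edge follows it. An interval of length $a$ meets $\Gamma$ with probability at most $a/L$. So $v$ is hit with probability at most $d_v/L$ and overflows with probability at most $(d_v-\sigma)^+/L$. Summing over all clients proves the bound.

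For the last claim, view $\theta$ as a point on a circle of length $L$. The numbers $s_i$ and $s_i-\sigma$ of all routes, taken modulo $L$, divide this circle into $O(|V|)$ half-open arcs. The outcome is constant on each arc, so we can try all outcomes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:routes}, we have $\E[c(W)]\le2\cdot\LP-R$ and $\Prob[v\notin Y]\le1-d_v$ for every client $v$. Applying Lemma~\ref{lem:split} with $\sigma=1/4$ and averaging over the routes gives
\[
\E[c(F)]\le2\cdot\LP-R+\frac43\sum_{v\in V}\Bigl(d_v(1-d_v)+\bigl(d_v-\tfrac14\bigr)^+\Bigr)\ell_v .
\]
For every real $d$ we have $(d-\frac14)^+\le d^2$, because $d^2-d+\frac14=(d-\frac12)^2\ge0$. Hence the coefficient of $\ell_v$ inside the sum is at most $d_v$. In other words, what a client saves by being last on its route covers the cost of its overflowing. Using $R\le\LP$, we conclude that
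\begin{equation}\label{eq:general}
\E[c(F)]\le2\cdot\LP-R+\frac43R=2\cdot\LP+\frac R3\le\frac73\cdot\LP .
\end{equation}
To obtain the same bound deterministically, apply the deterministic version of Lemma~\ref{lem:split} to the routes of every pair from Lemma~\ref{lem:sample}, and return the cheapest tree.
\end{proof}

\section{Reducing Capacitated Minimum Steiner Tree to CMST}\label{sec:steiner}

In the Capacitated Minimum Steiner Tree problem, the metric space also contains Steiner vertices, which have no demand. We look for a cheapest tree that contains $r$, all clients and any subset of the Steiner vertices, and whose branches have demand at most $1$.

Algorithm~\ref{alg:steiner} computes two solutions. The first ignores the Steiner vertices and is good when $R$ is large. The second splits a doubled Steiner tree, in the manner of~\cite{AG88}, and is good when $R$ is small.

\begin{algorithm}[h]
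\caption{Capacitated Minimum Steiner Tree using CMST}\label{alg:steiner}
\begin{algorithmic}[0]
\State \textbf{Input:} An instance of Capacitated Minimum Steiner Tree.
\State \textbf{Output:} A feasible tree.
\State Delete the Steiner vertices and compute a tree $F_1$ by Theorem~\ref{thm:general} (for unit demands, by Theorem~\ref{thm:main}).
\State Compute a $\rho$-approximate Steiner tree $H$ for $V\cup\{r\}$ in the original metric.
\State Turn $H$ into a single route through all clients, using Lemma~\ref{lem:double}.
\State Obtain $F_2$ by splitting this route using Lemma~\ref{lem:split} with $\sigma=0$ (for unit demands, as in Algorithm~\ref{alg:unit} with the best offset).
\State \Return the cheaper of $F_1$ and $F_2$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
Both $F_1$ and $F_2$ are feasible and are computed in polynomial time. Let $T^*$ be an optimal solution, of cost $\OPT$. We may assume that each of its branches contains a client. Let $\LP$ refer to the CMST instance without the Steiner vertices. We claim that
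\begin{equation}\label{eq:steinerlp}
\LP\le2\cdot\OPT-R .
\end{equation}
For each branch $B$ of $T^*$, let $z_B$ be a client of $B$ farthest from $r$. Since $B$ has demand at most $1$, its clients contribute at most $\ell_{z_B}$ to $R$. Apply Lemma~\ref{lem:double} to $B$ together with its root edge, with endpoint $z_B$ and with $U$ the set of clients of $B$. The resulting routes form a feasible solution without Steiner vertices. Their total cost is at most $2\cdot\OPT-\sum_B\ell_{z_B}\le2\cdot\OPT-R$, which proves \eqref{eq:steinerlp}.

Since $T^*$ is a Steiner tree for $V\cup\{r\}$, the route obtained from $H$ costs at most $2\rho\cdot\OPT$.

\medskip
\noindent\textbf{Case 1: General demands.}
By \eqref{eq:general}, \eqref{eq:steinerlp} and Lemma~\ref{lem:split},
\[
c(F_1)\le2\cdot\LP+\frac R3\le4\cdot\OPT-\frac53R
\qquad\text{and}\qquad
c(F_2)\le2\rho\cdot\OPT+2R .
\]
The cheaper tree costs at most $\frac6{11}c(F_1)+\frac5{11}c(F_2)\le\frac{24+10\rho}{11}\cdot\OPT$.

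\medskip
\noindent\textbf{Case 2: Unit demands.}
Equation~\eqref{eq:unitsplit} holds for any routes that visit each client exactly once. Together with Lemma~\ref{lem:derand} and \eqref{eq:steinerlp}, it gives
\[
c(F_1)\le2\cdot\LP\le4\cdot\OPT-2R
\qquad\text{and}\qquad
c(F_2)\le2\rho\cdot\OPT+R .
\]
The cheaper tree costs at most $\frac13c(F_1)+\frac23c(F_2)\le\frac{4+4\rho}{3}\cdot\OPT$.
\end{proof}

\section{Conclusion}

Sampling disjoint paths from the LP and doubling only the remaining edges gives approximation factors of $2$ for Unit-Demand CMST and $7/3$ for CMST. For unit demands, this determines the worst-case integrality gap of the standard relaxation. It does not determine the best factor achievable in polynomial time. By Corollary~\ref{cor:gap}, a constant below $2$ would need a lower bound stronger than (LP) with the rounded capacity inequalities.

For general demands, we have shown that the integrality gap of (LP) lies between $2$ and $7/3$, and we leave its exact value open. Our algorithm for the Steiner version uses the Steiner tree algorithm as a black box. It would be interesting to know whether disjoint paths can be sampled while the Steiner tree is being built, so that the spokes are absorbed there as well.

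\end{document}
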